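\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\nabla}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\title[Isospectral conformal metrics in dimension six]{Compactness of isospectral metrics for the conformal Laplacian in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a closed six-manifold the metrics of a given conformal class whose conformal Laplacians have a given spectrum form a $C^\infty$-compact set, modulo M\"obius maps on the round sphere. Nothing is assumed about the conformal class or the curvature. Writing the principal part of Branson's determinant functional as a sum of squares, we first bound the conformal factors in the critical space $W^{3,2}$. We then exclude concentration by comparing the determinant with its spectral truncations, and conclude by means of the heat invariants.
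\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 58J53, 58J52, 58J50, 53C18}

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$, and let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of a natural operator of Laplace type on $M$. They do not determine $g$ in general. The \emph{isospectral compactness problem} asks whether they at least confine it to a $C^\infty$-compact set, modulo diffeomorphisms. Two kinds of spectral invariants are classically used for this purpose: the coefficients of the heat trace, which are integrals of curvature polynomials, and the regularized determinant $e^{-\zeta'(0)}$, where $\zeta(z)=\sum_{\lambda_i\ne0}|\lambda_i|^{-z}$.

For the Laplacian on surfaces the problem was solved by Osgood, Phillips and Sarnak \cite{OPS}. Polyakov's formula turns the determinant into a $W^{1,2}$-bound on the conformal factor, and the heat invariants then control its higher derivatives. In dimension three, compactness within a conformal class is due to Brooks, Perry and Yang \cite{BPY} and to Chang and Yang \cite{CY90}; the recent preprint \cite{LWZ}, building on \cite{An}, removes the conformal restriction. For partial results in four-dimensional conformal classes see \cite{ChX,LW,Xu}. Above dimension four, the compactness theorems we know of assume an a priori bound on the curvature, either pointwise or in $L^p$ with $p>n/2$, see \cite{BPP,Gu93,Zh}.

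\medskip

For $n\ge3$, the operator which retains the conformal covariance of the two-dimensional Laplacian is the \emph{conformal Laplacian}
$$L_g=-\Delta_g+\frac{n-2}{4(n-1)}R_g .$$
Its Polyakov formula in dimension four was found by Branson and {\O}rsted \cite{BO91}. Branson, Chang and Yang \cite{BCY} deduced that determinant and volume bound the conformal factor in $W^{2,2}$. Their result holds on the sphere, and for locally symmetric Einstein backgrounds on which a certain conformal invariant is below its spherical value. General four-dimensional backgrounds are studied in \cite{CY95,EM}. In dimension six Branson \cite{Br95} obtained the formula for locally conformally flat metrics, and showed that the round metric on $S^6$ is extremal in its conformal class.

In this paper we settle the compactness problem for $L_g$ in every six-dimensional conformal class. Given a background metric $g_0$, put $g_w=e^{2w}g_0$ and $L_w=L_{g_w}$. We call a family of functions $w\in C^\infty(M)$ \emph{isospectral} if the operators $L_w$ all have the same eigenvalues, with multiplicities.

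\begin{thm}\label{t:main}
Let $(M,g_0)$ be a closed connected six-manifold, and let $\mathcal I$ be the set of all $w\in C^\infty(M)$ for which $L_w$ has a prescribed spectrum.
\begin{itemize}
\item[i)] If $(M,g_0)$ is not conformally equivalent to the round sphere, then $\mathcal I$ is compact in $C^\infty(M)$.
\item[ii)] If $(M,g_0)$ is the round sphere $S^6\subset\R^7$, then the functions $w\in\mathcal I$ with
\begin{equation}\label{bal}
\int_{S^6}x\,e^{6w}dv_{g_0}=0
\end{equation}
form a compact subset of $C^\infty(S^6)$.
\end{itemize}
\end{thm}

\begin{rem}
By Hersch's argument \cite{He}, \eqref{bal} can always be achieved by a M\"obius pull-back, so ii) gives compactness modulo M\"obius maps. The operator $L_0$ may have a kernel or negative eigenvalues, and no conformal invariant is required to lie below a threshold.
\end{rem}

The heat invariant which has critical scaling in dimension six is constant on the conformal class, so the first estimate has to come from the determinant. In Section \ref{s:det} we write its principal part as a sum of squares, controlling both $\int|\n^3w|^2$ and $\int|\n w|^6$. The second quantity absorbs every term containing the background curvature, and hence no explicit formula is needed for non-flat classes. In dimension four, completion of squares and the quartic gradient term are used in this way by Chang and Yang \cite{CY95} and by Esposito and Malchiodi \cite[Sections 2 and 6]{EM}. In Section \ref{s:bounds} we deduce a bound in $W^{3,2}$, showing that the spectrum prevents the mean of $w$ from tending to $-\infty$.

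Such a bound is scale invariant, and leaves room for concentration. Ruling this out is the main step of the proof.

\begin{thm}\label{t:strong}
On a closed six-manifold, an isospectral sequence which converges weakly in $W^{3,2}$ converges strongly in $W^{3,2}$.
\end{thm}

To prove it, we introduce in Section \ref{s:trunc} a determinant truncated at energy $1/t$. In Section \ref{s:conc} we smooth the weak limit $w$ at a variable radius, corresponding to length $\sqrt t$ for the possibly unbounded metric $g_w$, and show that the truncations recover the determinant functional at $w$. Therefore no energy is lost in the limit. The higher heat invariants then give Theorem \ref{t:main} in Section \ref{s:high}. A parametrix estimate is proved in the Appendix.

The argument relies on conformal covariance and on the explicit six-dimensional formula. It does not treat the Laplace--Beltrami operator, nor the dimensions $n=5$ and $n\ge7$.

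\medskip

\noindent{\bf Notation.} From now on $n=6$. Derivatives, norms, balls $B_r(x)$ and the measure $dv$ refer to $g_0$. Integrals without a domain are over $M$, $\|\cdot\|_p$ is the $L^p$-norm and $\ov w=\fint w\,dv$. The symbol $*$ stands for a linear combination of contractions. Since $L_w=e^{-4w}L_0e^{2w}$, the eigenfunctions of $L_w$ are $e^{-2w}u_i$, where
$$L_0u_i=\lambda_ie^{2w}u_i,\qquad\int e^{2w}u_iu_l\,dv=\delta_{il}.$$
We often use Trudinger's inequality in the following form: for each $p$, the integral of $e^{p|w|}$ is bounded on bounded subsets of $W^{3,2}$, on $M$ or on a ball.

\section{The determinant functional}\label{s:det}

In this section we recall the spectral invariants to be used and prove a coercivity estimate for the determinant. Write $e^{-tL_g}(x,x)\sim\sum_{k\ge0}a_k(g)(x)\,t^{k-3}$. The numbers $A_k(w)=\int a_k(g_w)e^{6w}dv$ are spectral invariants. In dimension six $180(4\pi)^3a_2=|Rm|^2-|Ric|^2+\frac1{10}R^2$ is the squared norm of the Weyl tensor, see \cite{PR,Br07}. Thus
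\begin{equation}\label{A02}
A_0(w)=\frac1{(4\pi)^3}\int e^{6w}dv,\qquad A_2(w)=\frac1{180(4\pi)^3}\int|W_{g_0}|^2e^{2w}dv .
\end{equation}
Fix a basis $(\varphi_a)$ of $\ker L_0$ and let $\Gamma(w)=\log\det\big(\int e^{2w}\varphi_a\varphi_b\,dv\big)$, with $\Gamma=0$ if the kernel is trivial. Denoting by $\zeta_w$ the zeta function of $L_w$, set
$$F(w)=\zeta_w'(0)+\Gamma(w)-\zeta_0'(0)-\Gamma(0).$$
Then $F-\Gamma$ is constant on isospectral families. By the variation formulas of \cite{BO86,BO91,PR} (see \cite[Section 2]{Br07}), $\kappa:=A_3(w)$ is independent of $w$, and
\begin{equation}\label{dF}
dF(w)\phi=2\int\phi\,a_3(g_w)e^{6w}dv .
\end{equation}
Here $d\Gamma(w)\phi=2\sum_{\lambda_i=0}\int\phi e^{2w}u_i^2dv$ cancels the kernel term in the variation of $\zeta'_w(0)$.

Let $V=\frac14(Ric-\frac R{10}g)$ be the Schouten tensor, let $J=R/10$, and put
$$\mathcal K(g)=\int\big(13|dJ|_g^2+34J^3-32J|V|_g^2\big)dv_g,\qquad c_*=\frac{2}{3\cdot7!\,(4\pi)^3}.$$
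Branson's formula (\cite{Br95}, see also \cite{Ju}) states that, for locally conformally flat $g_0$,
\begin{equation}\label{Bra}
F(w)=c_*\Big[5\int w\,(Q_{g_w}e^{6w}+Q_{g_0})dv+\mathcal K(g_w)-\mathcal K(g_0)\Big].
\end{equation}
The $Q$-curvature satisfies $Q_{g_w}e^{6w}=(-\Delta)^3w$ for flat $g_0$, and $\int Q_{g_0}dv=64\pi^3\chi(M)$ for locally conformally flat $g_0$. Taking $w$ constant, we get in the latter case
\begin{equation}\label{kappa}
2\kappa=640\pi^3c_*\,\chi(M).
\end{equation}

On an arbitrary background define
$$S=-\n^2w+dw\otimes dw-\tfrac12|\n w|^2g_0,\qquad s=\operatorname{tr}S,\qquad\mathring S=S-\tfrac s6g_0,$$
the vector fields $X=\n s$, $Y=s\n w$, $Z=S(\n w)$, and the functional
\begin{equation}\label{E}
\begin{split}
E(w)=\int\Big(&5|\n\Delta w|^2+5|X|^2+8|X-Y-2Z|^2\\
&+4|Y+2Z|^2+24|dw\otimes\mathring S|^2\Big)dv .
\end{split}
\end{equation}

\begin{lem}\label{l:sos}
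If $(M,g_0)$ is a flat torus, then $F=c_*E$.
\end{lem}

\begin{proof}
The Schouten tensor of $g_w$ is $S$, so
$$\mathcal K(g_w)=\int\big(13|X-2Y|^2+34s^3-32s|S|^2\big)dv.$$
With $p=|\n w|^2$, the definitions give
\begin{equation}\label{ids}
\Delta w=-s-2p,\qquad\n p=p\n w-2Z,\qquad\dv S=-\n\Delta w+\Delta w\n w=X-Y-4Z .
\end{equation}
Expanding one factor and integrating by parts,
\begin{align*}
\int s^3&=\int s^2(-\Delta w-2p)=\int\big(2X\cdot Y-2|Y|^2\big),\\
\int s|S|^2&=\int s\big\langle S,-\n^2w+dw\otimes dw-\tfrac p2g_0\big\rangle
=\int\big(X\cdot Z+X\cdot Y-3Y\cdot Z-\tfrac32|Y|^2\big).
\end{align*}
Hence
\begin{equation}\label{K1}
\mathcal K(g_w)=\int\big(13|X|^2-16X\cdot(Y+2Z)+32|Y|^2+96Y\cdot Z\big)dv.
\end{equation}
From \eqref{ids} we also get
$$\dv(Y-Z)=|S|^2-s^2+3Z\cdot\n w-\tfrac12ps,\qquad\dv(p^2\n w)=-p^2s-4pZ\cdot\n w,$$
and therefore
$$\dv\big(p(Y-Z)+\tfrac12p^2\n w\big)=p|S|^2+2|Z|^2-2Y\cdot Z-|Y|^2 .$$
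Add $24$ times this divergence to the integrand of \eqref{K1}. Since $p|S|^2=p|\mathring S|^2+\frac16|Y|^2$, the result is
$$13|X|^2-16X\cdot(Y+2Z)+12|Y+2Z|^2+24p|\mathring S|^2 .$$
This is the sum of the last four terms in \eqref{E}, and \eqref{Bra} concludes the proof.
\end{proof}

\begin{pro}\label{p:coer}
On any closed six-manifold there exists $C>0$ such that
\begin{equation}\label{coer}
\|\n^kw\|_{6/k}\le CE(w)^{k/6},\qquad k=1,2,3 .
\end{equation}
Moreover
\begin{equation}\label{dec}
F(w)=c_*E(w)+2\kappa\ov w+\mathcal B(w),\qquad|\mathcal B(w)|\le C\big(1+E(w)^{5/6}\big),
\end{equation}
where $\mathcal B$ extends to a weakly sequentially continuous functional on $W^{3,2}$. In particular $F$ extends continuously to $W^{3,2}$.
\end{pro}

\begin{proof}
Elliptic estimates give $\|\n^3w\|_2\le C\|\n\Delta w\|_2\le CE^{1/2}$. Integrating by parts, $\int|\n^2w|^3\le C\int|\n w||\n^2w||\n^3w|$, so that
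\begin{equation}\label{GN}
\|\n^2w\|_3^2\le C\|\n w\|_6E^{1/2}.
\end{equation}
As $Y+2Z=\frac43Y+2\mathring S(\n w)$, the last two terms of \eqref{E} control $|Y|^2$, hence also $|\n w|^2|S|^2$. By the definition of $S$ we have $|\n w|^2\le|S|+|\n^2w|$. Thus
$$\|\n w\|_6^6\le CE+C\|\n w\|_6^2\|\n^2w\|_3^2\le CE+C\|\n w\|_6^3E^{1/2}.$$
Together with \eqref{GN} this proves \eqref{coer}.

Let $\mathcal G(w)$ be the $L^2(dv)$-gradient of $F-c_*E$. By \eqref{dF} and the transformation laws of connection and curvature, $\mathcal G(w)$ is a universal linear combination of complete contractions of the tensors $\n^kw$, $k\ge1$, and $\n^lRm_{g_0}$. Giving these the weights $k$ and $l+2$, each contraction has total weight six. Commuting derivatives, we may take every $\n^kw$ to be symmetrized. The part of $\mathcal G$ without curvature factors then vanishes identically, by Lemma \ref{l:sos}. Each remaining term contains at most four derivatives of $w$ in total.

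Put $\hat w=w-\ov w$. Since $F(w)=F(\hat w)+2\kappa\ov w$, the identity in \eqref{dec} holds with $\mathcal B(w)=\int_0^1\int\hat w\,\mathcal G(\sigma w)\,dv\,d\sigma$. This is a finite sum of integrals
$$\int T*\hat w*\n^{k_1}w*\dots*\n^{k_l}w\,dv,\qquad l\ge0,\quad k_1+\dots+k_l\le4,$$
with fixed smooth tensors $T$. If $\n^4w$ occurs, we move one derivative onto $T*\hat w$. The inequalities of H\"older and Poincar\'e and \eqref{coer} now give the bound on $\mathcal B$. Finally, $\n^3w$ enters each term at most linearly, and $W^{3,2}$ embeds compactly in $W^{2,p}$ for $p<3$, in $W^{1,p}$ for $p<6$, and in $L^p$ for $p<\infty$. Since $\sum k_i/6<1$, every term is weakly sequentially continuous.
\end{proof}

\section{Moser--Trudinger inequalities and a priori bounds}\label{s:bounds}

The aim is now to control the term $2\kappa\ov w$ in \eqref{dec}. We use two known results. The first is the inequality of Adams and Fontana \cite{Ad,Fo}: $\int e^{384\pi^3u^2}dv\le C$ if $\ov u=0$ and $\|\n\Delta u\|_2\le1$. By Young's inequality it implies
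\begin{equation}\label{MT}
\log\int e^{6(u-\ov u)}dv\le\frac3{128\pi^3}\|\n\Delta u\|_2^2+C\qquad\text{for all }u\in W^{3,2}.
\end{equation}
The second is a theorem of Gursky \cite[Theorem A]{Gu94}: a closed locally conformally flat six-manifold of nonnegative scalar curvature has $\chi(M)\le2$, with equality only if it is conformally equivalent to the round sphere.

\begin{pro}\label{p:bound}
In case i) of Theorem \ref{t:main}, the set $\mathcal I$ is bounded in $W^{3,2}$. In case ii), so is the set of $w\in\mathcal I$ satisfying \eqref{bal}.
\end{pro}

\begin{proof}
Constants may depend on the prescribed spectrum. By \eqref{A02} the integral $\int e^{6w}dv$ is fixed. Hence $\ov w\le C$ and $\Gamma(w)\le C$, so that $F(w)\le C$. Moreover \eqref{MT} gives
\begin{equation}\label{mean}
-\ov w\le\frac1{256\pi^3}\|\n\Delta w\|_2^2+C.
\end{equation}
It suffices to prove that
\begin{equation}\label{goal}
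-2\kappa\ov w\le\frac{c_*}2E(w)+C\big(1+E(w)^{5/6}\big).
\end{equation}
Indeed \eqref{dec} then bounds $E(w)$, and we conclude by \eqref{coer} and \eqref{mean}.

\medskip\noindent{\bf Case 1:} $W_{g_0}\not\equiv0$ or $\lambda_1<0$. We claim that $\int e^{2w}dv\ge c>0$. If $W_{g_0}\not\equiv0$, this follows from \eqref{A02}, as $A_2$ is a fixed positive number. If $\lambda_1<0$, fix a smooth $u$ with $\int uL_0u\,dv<0$; then the claim follows from $\lambda_1\int e^{2w}u^2dv\le\int uL_0u\,dv$. Since
$$c\le e^{-2\Lambda}|M|+|\{w\ge-\Lambda\}|^{2/3}\Big(\int e^{6w}dv\Big)^{1/3},$$
we have $|\{w\ge-\Lambda\}|\ge c'>0$ for a fixed large $\Lambda$. This is the non-collapsing condition of \cite{CY90}. It yields $c'(-\Lambda-\ov w)\le\|w-\ov w\|_1\le CE^{1/6}$. Thus $|\ov w|\le C(1+E^{1/6})$, and \eqref{goal} holds whatever the value of $\kappa$.

\medskip\noindent{\bf Case 2:} $W_{g_0}\equiv0$, $\lambda_1\ge0$, and $M$ is not conformally the round sphere. The first eigenfunction gives a conformal metric of nonnegative scalar curvature, so $\chi(M)\le1$ by Gursky's theorem. If $\chi(M)\le0$, then $\kappa\le0$ by \eqref{kappa}, and $-2\kappa\ov w\le C$. If $\chi(M)=1$, then \eqref{kappa} and \eqref{mean} give
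$$-2\kappa\ov w\le\tfrac52c_*\|\n\Delta w\|_2^2+C\le\tfrac12c_*E+C.$$

\medskip\noindent{\bf Case 3:} $M=S^6$ is round and \eqref{bal} holds. We improve \eqref{mean} by the method of \cite{Au,CL}, letting the gradient terms absorb the errors as in \cite[Section 6]{EM}. By a finite covering, some ball $\Omega_1=B_{1/10}(x_0)$ carries a definite fraction of the measure $e^{6w}dv$. Taking the scalar product of \eqref{bal} with $x_0$, we see that $\Omega_2=S^6\setminus B_{1/2}(x_0)$ carries at least one third of it. Choose cut-off functions $0\le\eta_i\le1$ with disjoint supports and uniformly bounded $C^3$-norms, such that $\eta_i=1$ on $\Omega_i$. For $\hat w=w-\ov w$ we have $\int e^{6\hat w}\le C\int e^{6\eta_i\hat w}$, and by \eqref{coer}
$$\sum_{i=1}^2\|\n\Delta(\eta_i\hat w)\|_2^2\le\|\n\Delta w\|_2^2+C(1+E^{5/6}),\qquad\|\eta_i\hat w\|_1\le CE^{1/6}.$$
Applying \eqref{MT} to both functions $\eta_i\hat w$ and adding, we find
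$$-\ov w\le\frac1{512\pi^3}\|\n\Delta w\|_2^2+C(1+E^{5/6}).$$
Since $2\kappa=1280\pi^3c_*$, this implies \eqref{goal}.
\end{proof}

\section{Truncated determinants}\label{s:trunc}

We next approximate $F$ by functionals which, apart from $\Gamma$, are convergent sums over the spectrum. Fix a real even $\psi\in C_0^\infty(-\frac14,\frac14)$ such that the entire function $f(\lambda)=\int\psi(\sigma)\cos(\sigma\sqrt\lambda)\,d\sigma$ satisfies
\begin{equation}\label{mom}
f(0)=1,\qquad\int_0^\infty f(\lambda)\lambda^k\,d\lambda=0\quad\text{for }k=0,1,2 .
\end{equation}
To find it, start from any $f_0$ of this form with $f_0(0)=1$, and take $f(\lambda)=\sum_{i=0}^3c_if_0(4^{-i}\lambda)$; then \eqref{mom} follows from a Vandermonde system for the $c_i$. The function $f$ and its derivatives decay rapidly at $+\infty$. By finite propagation speed, the kernel $f(tL_g)(x,x)$, taken with respect to $dv_g$, depends only on the metric within $g$-distance $\sqrt t/4$ from $x$.

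Let $G$ solve $\lambda G'(\lambda)=-f(\lambda)$ on $\R\setminus\{0\}$, with $G(+\infty)=0$. For smooth $w$ and $t>0$ define
$$\Phi_t(w)=\sum_{\lambda_i\ne0}G(t\lambda_i)+\Gamma(w),\qquad\mathcal R_t(w)=\Phi_t(w)-F(w).$$
The functional $\mathcal R_t$ is constant on isospectral families, because $\Gamma$ cancels.

\begin{lem}\label{l:var}
For smooth $w$ and $\phi$,
\begin{equation}\label{d1}
d\Phi_t(w)\phi=2\int\phi\,f(tL_w)(x,x)\,e^{6w}dv .
\end{equation}
If $t\lambda_1\ge-1$, then, with $C$ depending only on $f$,
\begin{equation}\label{d2}
|d^2\Phi_t(w)(\phi,\phi)|\le C\int\phi^2e^{2w}\sum_i\frac{u_i^2}{(1+t^2\lambda_i^2)^2}\,dv .
\end{equation}
\end{lem}

\begin{proof}
The operator $P=e^{-w}L_0e^{-w}$ on $L^2(dv)$ has eigenvalues $\lambda_i$ and orthonormal eigenfunctions $e^wu_i$. Its derivative in the direction $\phi$ is $-(\phi P+P\phi)$, with matrix entries $-(\lambda_i+\lambda_l)\phi_{il}$, where $\phi_{il}=\int\phi e^{2w}u_iu_l\,dv$. The kernel has constant dimension, so the nonzero eigenvalues stay locally away from the singularity of $G$. The derivative of the sum in $\Phi_t$ is therefore $2\sum_{\lambda_i\ne0}f(t\lambda_i)\phi_{ii}$. Adding the derivative of $\Gamma$, we obtain $2\Tr(\phi f(tP))$, which is \eqref{d1}.

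Put $\xi_i=t\lambda_i$. The Daleckii--Krein formula for the derivative of $f(tP)$ gives
$$d^2\Phi_t(w)(\phi,\phi)=-2\sum_{i,l}\phi_{il}^2\,k(\xi_i,\xi_l),\qquad k(\xi,\xi')=(\xi+\xi')\frac{f(\xi)-f(\xi')}{\xi-\xi'},$$
with $k$ extended by continuity. For $-1\le\xi\le\xi'$ we have
$$|k(\xi,\xi')|\le C(1+\xi^2)^{-2}+C(1+\xi'^2)^{-2}.$$
This follows from the mean value theorem if $\xi'\le2|\xi|$, and from $|\xi+\xi'|\le3(\xi'-\xi)$ otherwise. Parseval's identity now yields \eqref{d2}.
\end{proof}

The next lemma estimates the first variation at a metric which is almost flat at the relevant scale. The power $b^3$ is what will match the norm of $W^{3,2}$. The integer $m\ge6$ is that of Lemma \ref{l:had}.

\begin{lem}\label{l:flat}
There exist $b_0,C>0$ with the following property. Let $v\in C^\infty(M)$, $x\in M$ and $0<r\le b\le b_0$, and suppose that
\begin{equation}\label{hyp}
r^k|\n^kv|\le b^{\min(k,3)}\quad\text{on }B_r(x),\qquad1\le k\le m.
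\end{equation}
Then, for $\tau=re^{v(x)}$ and $0<t\le\tau^2$,
$$e^{6v(x)}\big|f(tL_v)(x,x)-a_3(g_v)(x)\big|\le C\frac t{\tau^2}\frac{b^3}{r^6},\qquad e^{6v(x)}|f(tL_v)(x,x)|\le C\frac{b^3}{r^6}.$$
\end{lem}

\begin{proof}
Use normal coordinates at $x$, and put $\tilde v(y)=v(ry)-v(0)$ and $\theta=t/\tau^2$. In the variable $y\in B_1\subset\R^6$, the metric $\tau^{-2}g_v$ has components $h(y)=e^{2\tilde v(y)}g_0(ry)$. Let $\rho_\theta(h)=f(\theta L_h)(0,0)-a_3(h)(0)$. By scaling, it suffices to show that $|\rho_\theta(h)|\le C\theta b^3$ and $|a_3(h)(0)|\le Cb^3$.

Since $r\le b$, \eqref{hyp} gives $|\partial^k\tilde v|\le Cb^{\min(k,3)}$. Let $q$ be the second-order Taylor polynomial of $\tilde v$ at $0$, and let $h'(y)=e^{2q(y)}g_0(ry)$. Then $\|h-h'\|_{C^m(B_1)}\le Cb^3$, and both metrics are $Cb$-close to the Euclidean one in $C^m(B_1)$. For $b_0$ small, Lemma \ref{l:had} and the local formula for $a_3$ give
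$$|\rho_\theta(h)-\rho_\theta(h')|\le C\theta b^3,\qquad|a_3(h)(0)-a_3(h')(0)|\le Cb^3 .$$
Now let $\beta=Kb$. In the variable $z=\beta y$, the metric $h''=\beta^2h'$ has components $e^{2q(z/\beta)}g_0(rz/\beta)$, which are $C/K$-close to the Euclidean ones in $C^m(B_1)$. Fix $K$ so large that Lemma \ref{l:had} applies to $h''$, and require $b_0\le1/K$. Then
$$|\rho_\theta(h')|=\beta^6|\rho_{\beta^2\theta}(h'')|\le C\beta^8\theta,\qquad|a_3(h')(0)|=\beta^6|a_3(h'')(0)|\le C\beta^6,$$
and the lemma follows.
\end{proof}

For $v$ in a bounded subset of $C^m(M)$, condition \eqref{hyp} holds with fixed small $r$ and $b$. Integrating \eqref{dF} and \eqref{d1} along a segment, we deduce that
\begin{equation}\label{smooth}
\lim_{t\to0}\big(\mathcal R_t(v)-\mathcal R_t(v')\big)=0\qquad\text{for all }v,v'\in C^\infty(M).
\end{equation}
For the second variation we need a bound involving no derivatives of $w$.

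\begin{lem}\label{l:diag}
Let $w$ be smooth, $x\in M$, $t>0$, and let $r>0$ be small, depending on $g_0$. Suppose that $\omega=w-\log(\sqrt t/r)$ satisfies $\fint_{B_{2r}(x)}e^{56|\omega|}dv\le\Lambda$. Then
$$e^{2w}\sum_i\frac{u_i^2}{(1+t^2\lambda_i^2)^2}\le C_\Lambda\,r^{-6}e^{2\omega}\qquad\text{on }B_r(x).$$
\end{lem}

\begin{proof}
Given finitely many reals $c_i$, put
$$U_k=\sum_ic_i(t\lambda_i)^ku_i,\qquad N^2=t^{-1}r^{-4}\sum_ic_i^2(1+t^2\lambda_i^2)^2.$$
Since $e^{2w}=tr^{-2}e^{2\omega}$, we have $r^2L_0U_k=e^{2\omega}U_{k+1}$, and $\fint_{B_{2r}}e^{2\omega}U_k^2\le CN^2$ for $k=0,1,2$. Below, all norms on balls are averaged.

By H\"older's inequality, $U_k$ and $e^{2\omega}U_k$ are bounded by $C_\Lambda N$ in $L^{7/4}(B_{2r})$. Interior elliptic estimates and the embedding $W^{2,7/4}\subset L^4$ bound $U_1$ in $L^4(B_{3r/2})$, hence $e^{2\omega}U_1$ in $L^{7/2}(B_{3r/2})$. As $W^{2,7/2}\subset L^\infty$, a second application gives $|U_0|\le C_\Lambda N$ on $B_r$. For $y\in B_r$ choose $c_i=(1+t^2\lambda_i^2)^{-2}u_i(y)$. It follows that every partial sum of $\sum_i(1+t^2\lambda_i^2)^{-2}u_i(y)^2$ is at most $C_\Lambda t^{-1}r^{-4}$.
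\end{proof}

\section{Concentration analysis}\label{s:conc}

In this section we prove Theorem \ref{t:strong}. A function $w\in W^{3,2}$ need not be bounded, so a given length $\tau$ for $g_w$ may correspond to very different radii for $g_0$. We therefore mollify $w$ at a radius $r_\tau(x)$ which is determined by the mollified function itself.

\begin{pro}\label{p:smooth}
Let $w\in W^{3,2}$. There exist $\tau_0>0$, $H\in L^2$ and a smooth function $v_\tau(x)$ on $M\times(0,\tau_0]$ such that, with $r_\tau=\tau e^{-v_\tau}$:
\begin{itemize}
\item[a)] $|\n r_\tau|\le\frac1{10}$, and $r_\tau\to0$ uniformly as $\tau\to0$;
\item[b)] at each $x$, the function $v_\tau$ satisfies the assumptions of Lemma \ref{l:flat} with $r=r_\tau(x)$ and some $b$ such that $b^3\le r^3H(x)$;
\item[c)] the functions
$$\epsilon_\tau=r_\tau^{-3}|\tau\partial_\tau v_\tau|+\sum_{k=0}^3r_\tau^{k-3}|\n^k(w-v_\tau)|$$
are bounded in $L^2$, and $\|\epsilon_\tau\|_2\to0$ as $\tau\to0$.
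\end{itemize}
In particular $v_\tau\to w$ in $W^{3,2}$.
\end{pro}

\begin{proof}
Fix $\eta\in C_0^\infty(\R^6)$ with integral one and vanishing moments of orders $1,2,3$, and let $\eta_r=r^{-6}\eta(\cdot/r)$. Take a finite partition of unity $(\vartheta_\alpha)$ subordinate to coordinate charts. For small $r$, let $\Theta(\cdot,r)$ be the sum over $\alpha$ of the convolutions of $\vartheta_\alpha w$ with $\eta_r$, each computed in its chart. Put $\mathcal D=r\partial_r$ and
$$H_0=1+|w|^3+|\n w|^3+|\n^2w|^{3/2}+|\n^3w|,\qquad\mu(x,r)=r^3\fint_{B_{Kr}(x)}H_0\,dv,$$
where $K$ is large, depending on $\eta$ and the charts. By Sobolev's embedding $H_0$ lies in $L^2$, and so does its maximal function $H_0^*$. We have $r^3\le\mu\le r^3H_0^*(x)$. Also $\mu\le C\|H_0\|_{L^2(B_{Kr}(x))}$, which tends to zero uniformly in $x$ as $r\to0$.

For $l\ge1$, the kernel $\mathcal D^l\eta_r$ is the rescaling of a test function whose moments of orders $0,\dots,3$ vanish. Such a function is a sum of third derivatives of test functions with integral zero. In $\n^k\mathcal D^l\Theta$ we can thus move three derivatives onto $\vartheta_\alpha w$ if $l\ge1$, and $\min(k,3)$ derivatives if $l=0$. With H\"older's inequality we obtain, on $B_r(x)\times[r/2,2r]$,
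\begin{equation}\label{Th1}
\begin{aligned}
r^k|\n^k\Theta|&\le C\mu(x,r)^{\min(k,3)/3}&&(k\ge1),\\
r^k|\n^k\mathcal D^l\Theta|&\le C\mu(x,r)&&(k\ge0,\ l\ge1).
\end{aligned}
\end{equation}
In the second case the resulting kernels have integral zero, so Lebesgue's differentiation theorem gives
\begin{equation}\label{Th2}
r^{k-3}|\n^k\mathcal D^l\Theta(x,r)|\to0\quad\text{as }r\to0,\text{ for a.e. }x\qquad(l\ge1).
\end{equation}
Furthermore, for a.e. $x$ and $0\le k\le3$,
\begin{equation}\label{Th3}
r^{k-3}|\n^k\Theta(x,r)-\n^kw(x)|\ \text{ is at most $CH_0^*(x)$ and tends to $0$ as }r\to0.
\end{equation}
For $k=3$ this is again Lebesgue's theorem. For $k\le2$, write the difference as $\int_0^r\n^k\mathcal D\Theta(x,\sigma)\,d\sigma/\sigma$ and use \eqref{Th1}--\eqref{Th2}.

Choose $r_0$ so small that $\mu\le1$ and $|\mathcal D\Theta|\le\frac12$ for $r\le2r_0$. Then $\log r+\Theta(x,r)$ has derivative in $[\frac12,\frac32]$ with respect to $\log r$. Hence for $\tau\le\tau_0:=\min_xr_0e^{\Theta(x,r_0)}$ the equation
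$$r\,e^{\Theta(x,r)}=\tau$$
has a unique solution $r=r_\tau(x)\le r_0$. It is smooth, and $r_\tau\le r_0(\tau/\tau_0)^{2/3}$. Set $v_\tau=\Theta(\cdot,r_\tau)$, so that $v_\tau=\Theta(\cdot,\tau e^{-v_\tau})$. Evaluating the derivatives of $\Theta$ at $(x,r_\tau(x))$, we find
\begin{equation}\label{first}
\tau\partial_\tau v_\tau=\frac{\mathcal D\Theta}{1+\mathcal D\Theta},\qquad\n r_\tau=-\frac{r_\tau\n\Theta}{1+\mathcal D\Theta}.
\end{equation}
By \eqref{Th1}, a) holds if $r_0$ is small. Differentiating $k\le m$ times,
$$\n^kv_\tau=\n^k\Theta+\sum\n^i\mathcal D^l\Theta*\n^{k_1}v_\tau*\dots*\n^{k_l}v_\tau,$$
where $l,k_1,\dots,k_l\ge1$ and $i+k_1+\dots+k_l=k$. The only term on the right containing $\n^kv_\tau$ is $-\mathcal D\Theta\,\n^kv_\tau$. By induction $r_\tau^k|\n^kv_\tau|\le C$, and therefore
\begin{equation}\label{Th4}
r_\tau^k|\n^kv_\tau-\n^k\Theta|\le C\sum_{l\ge1,\ i+l\le k}r_\tau^i|\n^i\mathcal D^l\Theta| .
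\end{equation}
By a), \eqref{Th1} and \eqref{Th4}, condition \eqref{hyp} holds with $b=C\mu(x,r_\tau(x))^{1/3}$, and $b\le b_0$ if $r_0$ is small. This proves b), with $H=CH_0^*$. Finally, \eqref{Th1}--\eqref{Th4} show that $\epsilon_\tau\le CH_0^*$ and $\epsilon_\tau\to0$ almost everywhere. Dominated convergence gives c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:strong}]
Let $w_j\rightharpoonup w$ be the sequence, and apply Proposition \ref{p:smooth} to $w$. Throughout the proof $t=\tau^2$.

\medskip\noindent{\bf Step 1.} \emph{We have $\mathcal R_t(v_\tau)-\mathcal R_t(v_{\tau_0})\to0$ as $\tau\to0$.}

For $\tau\le\sigma\le\tau_0$, formulas \eqref{dF} and \eqref{d1}, Lemma \ref{l:flat} and b) give
$$\Big|\sigma\frac d{d\sigma}\mathcal R_t(v_\sigma)\Big|\le C\frac{\tau^2}{\sigma^2}\int|\sigma\partial_\sigma v_\sigma|\,r_\sigma^{-3}H\,dv\le C\frac{\tau^2}{\sigma^2}\|\epsilon_\sigma\|_2 .$$
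The claim follows, since $\int_\tau^{\tau_0}\tau^2\sigma^{-3}\|\epsilon_\sigma\|_2\,d\sigma\to0$ by c).

\medskip\noindent{\bf Step 2.} \emph{For small $\tau$,}
\begin{equation}\label{step2}
\limsup_{j\to\infty}|\Phi_t(w_j)-\Phi_t(v_\tau)|\le C\|\epsilon_\tau\|_2 .
\end{equation}

Put $\phi_j=w_j-v_\tau$ and $\phi=w-v_\tau$. We apply Taylor's formula along the segment $w'=v_\tau+\sigma\phi_j$, $0\le\sigma\le1$. By the theorems of Rellich and Trudinger, $\phi_j\to\phi$ and $e^{|\phi_j|}\to e^{|\phi|}$ in $L^p$ for all $p<\infty$. For the first-order term, Lemma \ref{l:flat} gives
$$\limsup_j|d\Phi_t(v_\tau)\phi_j|\le C\int|\phi|\,r_\tau^{-3}H\,dv\le C\|\epsilon_\tau\|_2 .$$

To use \eqref{d2} we check that the first eigenvalue of $L_{w'}$ is bounded below. For any $u$ and $\Lambda>0$,
$$\int uL_0u\ge c\|u\|_3^2-C\|u\|_2^2,\qquad\|u\|_2^2\le|\{w'<-\Lambda\}|^{1/3}\|u\|_3^2+e^{2\Lambda}\int e^{2w'}u^2 .$$
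The functions $w'$ are bounded in $L^1$ uniformly in $j,\sigma,\tau$. Choosing $\Lambda$ large we get $\lambda_1(L_{w'})\ge-C$, so that $t\lambda_1(L_{w'})\ge-1$ for small $\tau$.

Take a maximal family of points $x_a$ for which the balls $B_{r_a/4}(x_a)$ are disjoint, where $r_a=r_\tau(x_a)$. The family is finite. By a), the balls $B_a=B_{r_a}(x_a)$ cover $M$, their doubles $2B_a$ have uniformly bounded overlap, and
$$|v_\tau-\log(\tau/r_a)|=|\log(r_a/r_\tau)|\le1\qquad\text{on }2B_a .$$
Let $\delta_a^2=\sum_{k=0}^3r_a^{2k-6}\int_{2B_a}|\n^k\phi|^2dv$. Then $\sum_a\delta_a^2\le C\|\epsilon_\tau\|_2^2\le1$ for small $\tau$. The inequalities of Trudinger and Sobolev on the rescaled balls give
$$\fint_{2B_a}e^{56|\phi|}\le C,\qquad\fint_{2B_a}\phi^2e^{2|\phi|}\le\Big(\fint_{2B_a}\phi^4\Big)^{1/2}\Big(\fint_{2B_a}e^{4|\phi|}\Big)^{1/2}\le C\delta_a^2 .$$
Hence for $j$ large, depending on $\tau$, Lemma \ref{l:diag} applies to $w'$ on every $B_a$, with a constant independent of $\tau$. By \eqref{d2},
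$$\limsup_j\sup_\sigma|d^2\Phi_t(w')(\phi_j,\phi_j)|\le C\sum_ar_a^{-6}\int_{B_a}\phi^2e^{2|\phi|}dv\le C\|\epsilon_\tau\|_2^2 .$$
This proves \eqref{step2}.

\medskip\noindent{\bf Conclusion.} Isospectrality gives $\mathcal R_t(w_j)=\mathcal R_t(w_1)$, and so
\begin{align*}
F(w_j)-F(v_\tau)={}&\big[\Phi_t(w_j)-\Phi_t(v_\tau)\big]+\big[\mathcal R_t(v_\tau)-\mathcal R_t(v_{\tau_0})\big]\\
&+\big[\mathcal R_t(v_{\tau_0})-\mathcal R_t(w_1)\big].
\end{align*}
Let $j\to\infty$ and then $\tau\to0$. The three brackets vanish in the limit, by Step 2, Step 1 and \eqref{smooth} respectively. Since $F(v_\tau)\to F(w)$, we obtain $F(w_j)\to F(w)$. Proposition \ref{p:coer} then shows that $E(w_j)\to E(w)$.

The five tensors whose squares appear in \eqref{E}, evaluated at $w_j$, are bounded in $L^2$. By Rellich's theorem they converge as distributions, hence weakly in $L^2$, to their values at $w$. Each of the five integrals is thus lower semicontinuous along the sequence, and since their sum converges to $E(w)$, each converges to its value at $w$. In particular $\n\Delta w_j\to\n\Delta w$ strongly in $L^2$, and therefore $w_j\to w$ in $W^{3,2}$.
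\end{proof}

\section{Higher-order estimates and compactness}\label{s:high}

Once concentration is excluded, the invariants $A_k$ with $k\ge4$ control all derivatives. We use the formula of Branson, Gilkey and {\O}rsted \cite{BGO} for their leading terms. For the operator $-\Delta_g+\xi R_g$ and $k\ge3$, it states that the $k$-th integrated heat coefficient equals
\begin{equation}\label{BGO}
\gamma_k\int\big(\alpha_k(\xi)|\n^{k-2}R|^2+2|\n^{k-2}Ric|^2\big)dv_g
\end{equation}
up to terms of degree at least three in the curvature and its derivatives, where
$$\gamma_k=\frac{(-1)^k(4\pi)^{-3}}{2^{k+1}(2k+1)!!},\qquad\alpha_k(\xi)=k^2-k-1-4(2k+1)(k-1)\xi+4(4k^2-1)\xi^2 .$$
For $k\ge4$ set
$$\varrho_k=e^{(3-k)w},\qquad D_k=\Big(1+\sum_{i=1}^{k-1}|\n^iw|^{2(k-1)/i}\Big)^{\frac1{2(k-1)}},$$
so that $D_k\ge1$ and $|\n^iw|\le D_k^i$ for $1\le i\le k-1$.

\begin{lem}\label{l:Ak}
For each $k\ge4$ there exists $C$ such that, for all smooth $w$,
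$$\int\varrho_k^2|\n^kw|^2dv\le C|A_k(w)|+C\int\varrho_k^2D_k^{2k}dv .$$
\end{lem}

\begin{proof}
As in Proposition \ref{p:coer}, $A_k(w)=\int\varrho_k^2\,\mathcal P\,dv$, where $\mathcal P$ is a universal linear combination of complete contractions of $\n^iw$, $i\ge1$, and $\n^lRm_{g_0}$, of total weight $2k$. Integration by parts preserves this form, so we can arrange that $i\le k$ in every factor. A monomial with at most one factor $\n^kw$ is bounded by $C(|\n^kw|D_k^k+D_k^{2k})$. The other monomials are complete contractions of $\n^kw\otimes\n^kw$. Commuting derivatives and integrating by parts turns each of them into $|\n^kw|^2$, modulo monomials of the first kind. Hence, for a universal constant $c_k$,
$$\Big|A_k(w)-c_k\int\varrho_k^2|\n^kw|^2dv\Big|\le C\int\varrho_k^2\big(|\n^kw|D_k^k+D_k^{2k}\big)dv .$$

On a flat torus the monomials of the first kind are at least cubic in $w$, so $c_k$ can be read from the quadratic part of $A_k$ there. To first order $R=-10\Delta w$ and $Ric=-4\n^2w-(\Delta w)g_0$. Thus \eqref{BGO} gives
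$$c_k=\gamma_k\big(100\,\alpha_k(1/5)+60\big)=4\gamma_k(k-2)(k-3)\ne0 .$$
Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $(w_j)$ be a sequence in $\mathcal I$, satisfying \eqref{bal} in case ii). By Proposition \ref{p:bound} and Theorem \ref{t:strong}, we may assume that it converges strongly in $W^{3,2}$. Omitting the index $j$, we prove by induction on $k\ge4$ that along the sequence
\begin{equation}\label{ind}
\int\varrho_k^2\big(|\n^kw|^2+D_k^{2k}\big)dv\le C_k .
\end{equation}

Suppose first that
\begin{equation}\label{ui}
\int\varrho_k^2\,dv\le C\quad\text{and}\quad D_k^6\text{ is uniformly integrable}.
\end{equation}
By the definition of $D_k$ we have $|\n(\varrho_kD_k^{k-1})|\le C\varrho_k(|\n^kw|+D_k^k)$. Put $I=\int\varrho_k^2D_k^{2k}dv$. The embedding $W^{1,2}\subset L^3$, Lemma \ref{l:Ak} and the invariance of $A_k$ give
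$$\|\varrho_kD_k^{k-1}\|_3^2\le C\int\varrho_k^2\big(|\n^kw|^2+D_k^{2k}\big)dv\le C(1+I).$$
On the other hand, by H\"older's inequality,
$$I\le\Lambda^{2k}\int\varrho_k^2\,dv+\Big(\int_{\{D_k>\Lambda\}}D_k^6\,dv\Big)^{1/3}\|\varrho_kD_k^{k-1}\|_3^2 .$$
By \eqref{ui}, the last term is at most $\frac12(1+I)$ for a large $\Lambda$ independent of $j$. So $I$ is bounded, and \eqref{ind} follows from Lemma \ref{l:Ak}.

For $k=4$, property \eqref{ui} holds by Trudinger's inequality and by the strong convergence in $W^{3,2}$, hence in $W^{2,3}$ and $W^{1,6}$. Then \eqref{ind} bounds $\int e^{-2w}|\n w|^8$. As $e^w$ is bounded in every $L^p$, $p<\infty$, the gradient $\n w$ is bounded in $L^7$, and so $w$ is uniformly bounded. For $k\ge5$ we have
$$D_k^{2k-2}\le C\big(|\n^{k-1}w|^2+D_{k-1}^{2k-2}\big),\qquad2k-2>6 .$$
Since the weights are now bounded above and below, \eqref{ind} for $k-1$ implies \eqref{ui} for $k$. This completes the induction.

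The sequence is therefore bounded in every $W^{k,2}$, and it converges in $C^\infty(M)$. By the min-max principle the eigenvalues are continuous under uniform convergence of $w$, so the limit lies in $\mathcal I$. Condition \eqref{bal} also passes to the limit.
\end{proof}

\section{Appendix}

We prove here the estimate used in Lemma \ref{l:flat}, by following the dependence of Hadamard's parametrix on the metric. Let $\delta$ be the Euclidean metric on $B_1\subset\R^6$. For a smooth metric $h$ close to $\delta$ and $0<\theta\le1$, let
$$\rho_\theta(h)=f(\theta L_h)(0,0)-a_3(h)(0).$$
By finite propagation speed, this may be computed in any closed manifold containing $(B_{1/2},h)$.

\begin{lem}\label{l:had}
There exist $m\ge6$ and $\varepsilon_0,C>0$ such that, if $h$ and $h'$ are $\varepsilon_0$-close to $\delta$ in $C^m(B_1)$ and $0<\theta\le1$, then
$$|\rho_\theta(h)-\rho_\theta(h')|\le C\theta\,\|h-h'\|_{C^m(B_1)},\qquad|\rho_\theta(h)|\le C\theta .$$
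\end{lem}

\begin{proof}
Multiplying $h-\delta$ and $h'-\delta$ by a fixed cut-off function equal to one on $B_{1/2}$, we regard both metrics as defined on a fixed torus. Put $h_s=h+s(h'-h)$ for $0\le s\le1$, $L=L_{h_s}$ and $\nu=\|h-h'\|_{C^m}$. Let $d_s$ be the $h_s$-distance from $0$. For small $\varepsilon_0$, the set $\{d_s<1/3\}$ is a normal ball contained in $B_{1/2}$.

By Hadamard's construction \cite[Section 17.4]{Ho}, for times $\sigma\le1/4$ the forward fundamental solution of $\partial_\sigma^2+L$ with pole $0$ has the form
$$\sum_{k=0}^N\mathsf u_k(s,y)\,\mathsf E_k(\sigma,d_s(y))+\mathsf R_s(\sigma,y).$$
Here $\mathsf E_k$ is the Riesz distribution supported in $\sigma\ge0$ and proportional to $(\sigma^2-d^2)_+^{k-5/2}$, the $\mathsf u_k$ solve the transport equations, and
\begin{equation}\label{rem}
(\partial_\sigma^2+L)\mathsf R_s=-(L\mathsf u_N)\,\mathsf E_N(\sigma,d_s),\qquad\mathsf R_s=0\ \text{ for }\sigma<0 .
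\end{equation}
The functions $d_s^2$ and $\mathsf u_k$ are obtained from the geodesic equation by differentiations and integrations along rays. Given $N$ and $l$, for $m$ large they are therefore bounded in $C^l$, and their $s$-derivatives are $O(\nu)$ in $C^l$. For $N$ large compared with $l$, the same is true of the right-hand side of \eqref{rem}, as a function of $(\sigma,y)$. Apply the energy estimates for the wave equation first to \eqref{rem} and then to its $s$-derivative. With $l$ large, Sobolev's embedding gives $\|\partial_s\mathsf R_s\|_{C^3}\le C\nu$. Since $\mathsf R_s$ vanishes for $\sigma<0$,
\begin{equation}\label{rem2}
|\partial_s\partial_\sigma\mathsf R_s(\sigma,0)|\le C\nu\sigma^2 .
\end{equation}

On the diagonal the transport coefficients are universal multiples of the heat coefficients, and the parametrix reads
$$\cos(\sigma\sqrt L)(0,0)=\sum_{k=0}^Na_k(h_s)(0)\,\mathsf e_k(\sigma)+(\partial_\sigma\mathsf R_s)(|\sigma|,0),$$
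with the even distributions
$$\mathsf e_k=\frac1{(2-k)!}\int_0^\infty\cos(\sigma\sqrt\lambda)\lambda^{2-k}d\lambda\quad(k\le2),\qquad\mathsf e_k=\frac{(k-3)!}{(2k-6)!}\,\sigma^{2k-6}\quad(k\ge3).$$
Pair this identity with $\theta^{-1/2}\psi(\sigma/\sqrt\theta)$. The left-hand side gives $f(\theta L)(0,0)$. By \eqref{mom}, the terms with $k\le2$ give zero, and the term $k=3$ gives $a_3(h_s)(0)$. The remaining terms add up to $\rho_\theta(h_s)$. Their $s$-derivatives are $O(\theta\nu)$, by \eqref{rem2} and the bound $|\partial_sa_k(h_s)(0)|\le C\nu$. This proves the first inequality. The second follows by taking $h'=\delta$, for which $\rho_\theta$ vanishes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} D. R. Adams, \emph{A sharp inequality of J. Moser for higher order derivatives}, Ann. of Math. 128 (1988), 385--398.

\bibitem{An} M. T. Anderson, \emph{Remarks on the compactness of isospectral sets in low dimensions}, Duke Math. J. 63 (1991), 699--711.

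\bibitem{Au} T. Aubin, \emph{Meilleures constantes dans le th\'eor\`eme d'inclusion de Sobolev et un th\'eor\`eme de Fredholm non lin\'eaire pour la transformation conforme de la courbure scalaire}, J. Funct. Anal. 32 (1979), 148--174.

\bibitem{Br95} T. P. Branson, \emph{Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. 347 (1995), 3671--3742.

\bibitem{Br07} T. P. Branson, \emph{$Q$-curvature, spectral invariants, and representation theory}, SIGMA 3 (2007), paper 090.

\bibitem{BCY} T. P. Branson, S.-Y. A. Chang and P. C. Yang, \emph{Estimates and extremals for zeta function determinants on four-manifolds}, Comm. Math. Phys. 149 (1992), 241--262.

\bibitem{BGO} T. P. Branson, P. B. Gilkey and B. {\O}rsted, \emph{Leading terms in the heat invariants}, Proc. Amer. Math. Soc. 109 (1990), 437--450.

\bibitem{BO86} T. P. Branson and B. {\O}rsted, \emph{Conformal indices of Riemannian manifolds}, Compositio Math. 60 (1986), 261--293.

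\bibitem{BO91} T. P. Branson and B. {\O}rsted, \emph{Explicit functional determinants in four dimensions}, Proc. Amer. Math. Soc. 113 (1991), 669--682.

\bibitem{BPP} R. Brooks, P. Perry and P. Petersen, \emph{Compactness and finiteness theorems for isospectral manifolds}, J. Reine Angew. Math. 426 (1992), 67--89.

\bibitem{BPY} R. Brooks, P. Perry and P. Yang, \emph{Isospectral sets of conformally equivalent metrics}, Duke Math. J. 58 (1989), 131--150.

\bibitem{CY90} S.-Y. A. Chang and P. C. Yang, \emph{Isospectral conformal metrics on 3-manifolds}, J. Amer. Math. Soc. 3 (1990), 117--145.

\bibitem{CY95} S.-Y. A. Chang and P. C. Yang, \emph{Extremal metrics of zeta function determinants on 4-manifolds}, Ann. of Math. 142 (1995), 171--212.

\bibitem{ChX} R. Chen and X. Xu, \emph{Compactness of isospectral conformal metrics and isospectral potentials on a 4-manifold}, Duke Math. J. 84 (1996), 131--154.

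\bibitem{CL} W. Chen and C. Li, \emph{Prescribing Gaussian curvatures on surfaces with conical singularities}, J. Geom. Anal. 1 (1991), 359--372.

\bibitem{EM} P. Esposito and A. Malchiodi, \emph{Critical metrics for log-determinant functionals in conformal geometry}, arXiv:1906.08188.

\bibitem{Fo} L. Fontana, \emph{Sharp borderline Sobolev inequalities on compact Riemannian manifolds}, Comment. Math. Helv. 68 (1993), 415--454.

\bibitem{Gu93} M. J. Gursky, \emph{Compactness of conformal metrics with integral bounds on curvature}, Duke Math. J. 72 (1993), 339--367.

\bibitem{Gu94} M. J. Gursky, \emph{Locally conformally flat four- and six-manifolds of positive scalar curvature and positive Euler characteristic}, Indiana Univ. Math. J. 43 (1994), 747--774.

\bibitem{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970), A1645--A1648.

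\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{Ju} A. Juhl, \emph{Heat kernel expansions, ambient metrics and conformal invariants}, arXiv:1411.7851.

\bibitem{LWZ} Y. Li, Y. Wu and J. Zhou, \emph{Shortest closed geodesics on three-dimensional isospectral manifolds}, arXiv:2609.28380.

\bibitem{LW} X. Liu and Z. Wang, \emph{On isospectral compactness in conformal class for 4-manifolds}, arXiv:1606.02070.

\bibitem{OPS} B. Osgood, R. Phillips and P. Sarnak, \emph{Compact isospectral sets of surfaces}, J. Funct. Anal. 80 (1988), 212--234.

\bibitem{PR} T. Parker and S. Rosenberg, \emph{Invariants of conformal Laplacians}, J. Differential Geom. 25 (1987), 199--222.

\bibitem{Xu} K. Xu, \emph{Compactness of isospectral conformal metrics on 4-manifolds}, arXiv:1911.13100.

\bibitem{Zh} G. Zhou, \emph{Compactness of isospectral compact manifolds with bounded curvatures}, Pacific J. Math. 181 (1997), 187--200.

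\end{thebibliography}

\end{document}
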